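\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\ot}{\otimes}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\SL}{\operatorname{SL}}
\title{Matched pairs of Lie algebras and\\ insoluble products of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study groups $G=AB$ that are products of two nilpotent subgroups, and we show that the derived length of $G$ is not controlled by the nilpotency classes of $A$ and $B$.

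To a matched pair of Lie algebras over $\F_p$ we associate matched pairs of finite $p$-groups, made of group-like elements of a double crossed product Hopf algebra. Applying this to a Lie algebra of dimension five, we obtain finite $2$-groups of every derived length that are products of an elementary abelian subgroup and a subgroup of class at most two. This answers Kazarin's Problem 14.43 of the Kourovka Notebook in the negative.

We then realize the examples by $3\times3$ matrices, and we construct a nontrivial perfect group with a factorization of the same kind. Hence the Kegel--Wielandt theorem fails for infinite groups. In addition, we obtain a skew brace with nilpotent multiplicative group and insoluble additive group, which answers a question of Smoktunowicz and Vendramin.
\end{abstract}

\section{Introduction}

The aim of the theory of factorized groups is to recover the structure of a group
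\begin{equation}
G=AB=\{ab\mid a\in A,\ b\in B\}
\end{equation}
from that of its subgroups $A$ and $B$, neither of which is assumed to be normal. The model result is the theorem of It\^o \cite{Ito}: if $A$ and $B$ are abelian, then $G$ is metabelian. It holds for finite and infinite groups alike.

For nilpotent factors, it was proved in \cite{Wie,Keg61} that a \emph{finite} group $G=AB$ is soluble. This is the Kegel--Wielandt theorem. Unlike It\^o's theorem, it gives no estimate for the derived length, and it leaves two questions.
\begin{itemize}
\item[(I)] Is the derived length of a finite group $G=AB$ bounded by a function of the nilpotency classes $\alpha$ and $\beta$ of $A$ and $B$?
\item[(II)] Is every product of two nilpotent groups soluble?
\end{itemize}

For a long time the expected bound in (I) was $\alpha+\beta$. By \cite{HH} it is valid when $A$ and $B$ have coprime orders. In general the term $G^{(\alpha+\beta)}$ of the derived series is nilpotent \cite{Gro,Pen}, so that the difficulty lies with $p$-groups. Examples of small derived length exceeding $\alpha+\beta$ were found in \cite{CS}. Question (I) was then recorded by Kazarin as \cite[Problem 14.43]{Kou}. The bounds obtained for $p$-groups in \cite{Mor,Man} involve the orders of the commutator subgroups of the factors, rather than their classes.

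Question (II) has a positive answer for linear groups over a field \cite{Keg65}. We refer to \cite{AFG} for its history and for other partial results. We know of no earlier answer to either question, even when $A$ is abelian and $B$ has class two.

The parallel question for finite dimensional Lie algebras is settled. A sum of two nilpotent subalgebras is soluble in characteristic zero \cite{Got} and in odd characteristic \cite{Pan}; see also \cite{Zus}. In characteristic two there is a counterexample, due to Petravchuk \cite{Pet}.

Our setting of matched pairs is that of the thesis \cite{Sut}. There, following \cite{Maj}, a Lie algebra decomposition $\fg=\fa\oplus\fb$ is converted into a decomposition
\begin{equation}\label{eq-intro-U}
U(\fg)\cong U(\fa)\bowtie U(\fb)
\end{equation}
of Hopf algebras, and the representative functions on an enveloping algebra take the place of the functions on a group. Matched pairs of Lie algebras and of groups are thereby placed in a single framework.

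We use the decomposition \eqref{eq-intro-U} in positive characteristic, where there may be no Lie group or smooth algebraic group behind $\fg$. The Hopf algebras in \eqref{eq-intro-U} still have many group-like elements once the scalars are extended to a ring with nilpotents. These elements form a factorized group whose factors inherit the nilpotency classes of $\fa$ and $\fb$. If $\fg$ is not soluble, the derived length grows with the ring. Petravchuk's phenomenon can therefore be carried over to groups.

As a result, both (I) and (II) have negative answers, and the groups are easy to write down. Let $I$ be an ideal of a commutative $\F_2$-algebra such that $s^2=0$ for every $s\in I$, and let
\begin{equation}\label{eq-G}
G(I)=\{g\in 1+M_3(I)\mid gg^T=1,\ \det g=1\}.
\end{equation}
We prove that $G(I)$ is the product of its diagonal subgroup, which is elementary abelian, and the stabilizer of the vector $(1,1,1)^T$, which has class at most two. On the other hand,
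\begin{equation}
G(I)^{(d)}=1\quad\text{if and only if}\quad I^{2^d}=0.
\end{equation}
Suitable choices of $I$ give finite $2$-groups of every derived length (Theorem \ref{thm-finite}) and a nontrivial perfect group (Theorem \ref{thm-perfect}). In particular, It\^o's case $\alpha=\beta=1$ is the only one in which a bound exists.

Several ingredients are not new. The correspondence between restricted Lie algebras and infinitesimal groups is classical \cite[II, \S7]{DG}, and its compatibility with exact factorizations is recorded in \cite{AN}. Nil rings have long been used to turn Lie commutators into group commutators, for instance in the construction of insoluble varieties of groups \cite{Raz}. The Lie algebra we start from is an example of the kind found in \cite{Pet}. Our contribution is the application to questions (I) and (II).

The paper is arranged as follows. Section \ref{sec-prelim} collects what we need on matched pairs and commutators. In Section \ref{sec-transfer} we pass from matched pairs of Lie algebras to matched pairs of finite $p$-groups, for any prime $p$. Section \ref{sec-products} contains the counterexamples and the application to skew braces. Section \ref{sec-future} describes two questions that remain.

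\section{Preliminaries}\label{sec-prelim}

This section fixes the notation and recalls a few elementary facts. All associative algebras are unital, and $k$ denotes the field $\F_p$.

\subsection{Matched pairs}

We use the description of matched pairs by factorizations; see \cite{Maj} or \cite[Chapter 2]{Sut} for the equivalent description by mutual actions.

Two subgroups $A,B$ of a group $G$ form a \emph{matched pair} if the multiplication $A\times B\to G$ is bijective, that is, if $G=AB$ and $A\cap B=1$. We then write $G=A\bowtie B$. Two subalgebras $\fa,\fb$ of a Lie algebra $\fg$ over $k$ form a matched pair if $\fg=\fa\oplus\fb$ as a vector space, and we write $\fg=\fa\bowtie\fb$.

The enveloping algebra $U(\fg)$ is a Hopf algebra with $\Delta(x)=x\ot1+1\ot x$ and $\varepsilon(x)=0$ for $x\in\fg$. If $\fg=\fa\bowtie\fb$, then by the Poincar\'e--Birkhoff--Witt theorem the multiplication
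\begin{equation}\label{eq-PBW}
U(\fa)\ot U(\fb)\longrightarrow U(\fg)
\end{equation}
is an isomorphism of coalgebras. This is the decomposition \eqref{eq-intro-U}.

\subsection{Commutators}

We write $(g,h)=g^{-1}h^{-1}gh$ in a group, and $[x,y]$ for a Lie bracket or a ring commutator. The derived series begins with $G^{(0)}=G$, and the derived length is the least $d$ with $G^{(d)}=1$. We define words $\delta_d$ in $2^d$ letters by $\delta_0(g_1)=g_1$ and
\begin{equation}
\delta_{d+1}(g_1,\dots,g_{2^{d+1}})=\big(\delta_d(g_1,\dots,g_{2^d}),\ \delta_d(g_{2^d+1},\dots,g_{2^{d+1}})\big).
\end{equation}
The values of $\delta_d$ lie in $G^{(d)}$. The same symbol denotes the corresponding Lie monomial, whose values span $\fg^{(d)}$.

We shall use the standard fact that a group is nilpotent of class at most $c$ as soon as all left-normed commutators of weight $c+1$ in a set of generators are trivial.

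\begin{lemma}\label{lem-comm}
Let $D$ be an associative algebra over a commutative ring $K$.
\begin{itemize}
\item[(i)] If $s,t\in K$ satisfy $s^2=t^2=0$, then for all $x,y\in D$
\begin{equation}\label{eq-comm}
(1+sx)(1+sy)=1+s(x+y),\qquad (1+sx,\,1+ty)=1+st[x,y].
\end{equation}
\item[(ii)] If $J$ is an ideal of $K$ and $G\subseteq 1+JD$ is a group of units, then $G^{(d)}\subseteq 1+J^{2^d}D$ for all $d\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The first formula in \eqref{eq-comm} is clear, and it shows that $(1+sx)^{-1}=1-sx$. For any units $g,h$ we have
\begin{equation}\label{eq-gh}
(g,h)=1+g^{-1}h^{-1}[g-1,h-1].
\end{equation}
Since $st(1-sx)(1-ty)=st$, this gives the second formula. Part (ii) follows from \eqref{eq-gh} by induction on $d$.
\end{proof}

\section{Matched pairs of groups associated to matched pairs of Lie algebras}\label{sec-transfer}

Here we turn a decomposition of a Lie algebra over $k$ into factorizations of finite $p$-groups. We first factorize the group of all group-like elements, and then we select finite subgroups that respect the factorization. The Lie algebras may have any dimension.

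\subsection{Group-like elements}

For a commutative $k$-algebra $K$, let
\begin{equation}
\cG_K(\fg)=\{g\in U(\fg)\ot K\mid \Delta(g)=g\ot_K g,\ \varepsilon(g)=1\}.
\end{equation}
This is a group under multiplication. By evaluation, its elements are $K$-valued characters of the commutative Hopf algebra of representative functions on $U(\fg)$. If $x\in\fg$ and $s\in K$ has square zero, then $1+sx\in\cG_K(\fg)$.

\begin{proposition}\label{prop-grouplike}
If $\fg=\fa\bowtie\fb$, then $\cG_K(\fg)=\cG_K(\fa)\bowtie\cG_K(\fb)$.
\end{proposition}

\begin{proof}
By \eqref{eq-PBW} we may identify $U(\fg)\ot K$ with the tensor product of the $K$-coalgebras $U(\fa)\ot K$ and $U(\fb)\ot K$. The maps $q_\fa=\Id\ot\varepsilon$ and $q_\fb=\varepsilon\ot\Id$ onto the two factors are coalgebra maps, and $(q_\fa\ot q_\fb)\circ\Delta$ is the identity. Hence a group-like element $g$ is the product of the group-like elements $q_\fa(g)$ and $q_\fb(g)$. Conversely, if $g=ab$ with $a\in\cG_K(\fa)$ and $b\in\cG_K(\fb)$, then $a=q_\fa(g)$ and $b=q_\fb(g)$.
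\end{proof}

\subsection{Finite $p$-groups}

We now take for $K$ the algebra
\begin{equation}\label{eq-Kn}
K_n=k[t_1,\dots,t_n]/(t_1^2,\dots,t_n^2),\qquad I_n=(t_1,\dots,t_n).
\end{equation}
The ideal $I_n$ has a basis of monomials $t_S=\prod_{i\in S}t_i$, indexed by the nonempty subsets $S\subseteq\{1,\dots,n\}$, and $I_n^m=0$ if and only if $m>n$. For $x\in\fg$ we put
\begin{equation}
\gamma_S(x)=1+t_Sx\in\cG_{K_n}(\fg).
\end{equation}
By Lemma \ref{lem-comm}, each $\gamma_S$ is an injective homomorphism from the additive group of $\fg$, and
\begin{equation}\label{eq-gamma}
\big(\gamma_S(x),\gamma_T(y)\big)=
\begin{cases}
\gamma_{S\cup T}([x,y])&\text{if } S\cap T=\emptyset,\\
1&\text{otherwise.}
\end{cases}
\end{equation}

\begin{definition}
An $n$-system in $\fg$ is a family $\cV=(V_S)$ of finite dimensional subspaces of $\fg$, indexed by the nonempty subsets of $\{1,\dots,n\}$, such that $[V_S,V_T]\subseteq V_{S\cup T}$ whenever $S\cap T=\emptyset$. We denote by $\Gamma(\cV)$ the group generated by the subgroups $\gamma_S(V_S)$.
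\end{definition}

\begin{lemma}\label{lem-order}
The group $\Gamma(\cV)$ is a finite $p$-group of order $\prod_S|V_S|$. If $\fg$ is nilpotent of class at most $c$, then so is $\Gamma(\cV)$.
\end{lemma}

\begin{proof}
List the nonempty subsets as $S_1,\dots,S_N$ in order of nondecreasing cardinality. Let $\Gamma_i$ be generated by the $\gamma_{S_j}(V_{S_j})$ with $j\geq i$, so that $\Gamma_1=\Gamma(\cV)$ and $\Gamma_{N+1}=1$.

By \eqref{eq-gamma}, the subgroup $\gamma_{S_i}(V_{S_i})$ normalizes $\Gamma_{i+1}$. No $S_j$ with $j>i$ is contained in $S_i$, so the coefficient of $t_{S_i}$ is zero in every element of $\Gamma_{i+1}$. Hence $\gamma_{S_i}(V_{S_i})\cap\Gamma_{i+1}=1$, and $|\Gamma_i|=|V_{S_i}|\,|\Gamma_{i+1}|$. This proves the first claim.

Again by \eqref{eq-gamma}, a left-normed commutator of $c+1$ generators is either $1$ or of the form $\gamma_S(z)$, where $z$ is a Lie commutator of weight $c+1$. This proves the second claim.
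\end{proof}

These observations combine to give the main result of the section.

\begin{theorem}\label{thm-transfer}
Let $\fg=\fa\bowtie\fb$ be a Lie algebra over $\F_p$, where $\fa$ and $\fb$ are nilpotent of classes at most $\alpha$ and $\beta$. If $\fg^{(d)}\neq0$, then there is a finite $p$-group $G=A\bowtie B$ of derived length $d+1$ in which $A$ and $B$ have classes at most $\alpha$ and $\beta$.
\end{theorem}

\begin{proof}
Let $n=2^d$, and choose $x_1,\dots,x_n\in\fg$ with $\delta_d(x_1,\dots,x_n)\neq0$. For a subspace $W\subseteq\fg$, let $\overline W$ be the sum of its projections to $\fa$ and to $\fb$. Then $W\subseteq\overline W$, and $\overline W$ is finite dimensional if $W$ is. By induction on $|S|$ we define
\begin{equation}
V_{\{i\}}=\overline{kx_i},\qquad
V_S=\overline{\sum_{\emptyset\neq T\subsetneq S}[V_T,V_{S\setminus T}]}\quad\text{for } |S|\geq2.
\end{equation}
This is an $n$-system $\cV$ in $\fg$, and $V_S=(V_S\cap\fa)\oplus(V_S\cap\fb)$ for every $S$. The families $(V_S\cap\fa)$ and $(V_S\cap\fb)$ are $n$-systems in $\fa$ and $\fb$. Let $A$ and $B$ be the corresponding subgroups of $G=\Gamma(\cV)$.

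By Proposition \ref{prop-grouplike} we have $A\cap B=1$, and by Lemma \ref{lem-order} we have $|A|\,|B|=|G|$. Thus $G=A\bowtie B$. The same lemma bounds the classes of $A$ and $B$.

Finally, \eqref{eq-gamma} gives
\begin{equation}
\delta_d\big(\gamma_{\{1\}}(x_1),\dots,\gamma_{\{n\}}(x_n)\big)=1+t_1\cdots t_n\,\delta_d(x_1,\dots,x_n)\neq1,
\end{equation}
so that $G^{(d)}\neq1$. Since $I_n^{2n}=0$, Lemma \ref{lem-comm}(ii) gives $G^{(d+1)}=1$.
\end{proof}

\section{Products of two nilpotent groups}\label{sec-products}

From now on $p=2$. We first answer question (I) by applying Theorem \ref{thm-transfer}. We then carry out the same decomposition directly on a matrix group. This gives a second, independent proof, and it also leads to the infinite examples.

\subsection{Unbounded derived length via Lie algebra decomposition}

Let $v_1,v_2,v_3$ be the standard basis of $\F_2^3$, let $\langle\,,\rangle$ be the dot product, and let $E_{ij}$ be the matrix units. For $i\neq j$ we set
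\begin{equation}
X_{ij}=E_{ij}+E_{ji},\qquad P_{ij}=E_{ii}+E_{jj},\qquad Y_{ij}=X_{ij}+P_{ij}=(v_i+v_j)(v_i+v_j)^T.
\end{equation}
For distinct $i,j,l$ we have
\begin{equation}\label{eq-X}
X_{ij}^2=P_{ij},\qquad X_{ij}X_{jl}=E_{il},\qquad [X_{ij},X_{jl}]=X_{il}.
\end{equation}

In characteristic two the commutator of two symmetric matrices is symmetric. So the symmetric $3\times3$ matrices of trace zero over $\F_2$ form a Lie algebra $\fg$, with basis $P_{13},P_{23},X_{12},X_{13},X_{23}$. Let $\fa$ be spanned by $P_{13},P_{23}$, and let $\fb$ be spanned by $Y_{12},Y_{13},Y_{23}$.

\begin{lemma}[cf.\ \cite{Pet}]\label{lem-Lie}
We have $\fg=\fa\bowtie\fb$, where $\fa$ is abelian and $\fb$ is nilpotent of class two. The Lie algebra $\fg$ is not soluble.
\end{lemma}

\begin{proof}
The space $\fa$ consists of the diagonal matrices in $\fg$, so it is an abelian subalgebra. Since $Y_{ij}\equiv X_{ij}$ modulo $\fa$, we have $\fg=\fa\oplus\fb$.

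Let $w,w'$ be two of the three vectors $v_i+v_j$. The third one is $w+w'$, and $\langle w,w'\rangle=1$. Therefore
\begin{equation}
[ww^T,w'w'^T]=ww'^T+w'w^T=Y_{12}+Y_{13}+Y_{23}=:Z.
\end{equation}
It follows that $[Y_{ij},Z]=Z+Z=0$, so $\fb$ is a subalgebra of class two. By \eqref{eq-X}, the $X_{ij}$ span a nonzero perfect subalgebra of $\fg$.
\end{proof}

\begin{corollary}
For every $d\geq1$ there is a finite $2$-group of derived length $d$ that is the product of an abelian subgroup and a subgroup of class at most two.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm-transfer} to the matched pair of Lemma \ref{lem-Lie}.
\end{proof}

\subsection{Unbounded derived length via matrix group decomposition}

Let $K$ be a commutative $\F_2$-algebra. We call an ideal $I\subseteq K$ \emph{admissible} if $s^2=0$ for every $s\in I$. In that case $u^2=1$ for every $u\in1+I$. Since squaring is additive, the ideals $I_n$ of \eqref{eq-Kn} are admissible.

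We fix an admissible ideal $I$ and consider the group $G(I)$ of \eqref{eq-G}. With $v=v_1+v_2+v_3$, the counterparts of $\fa$ and $\fb$ are the subgroups
\begin{align}
A(I)&=\{\diag(u_1,u_2,u_3)\mid u_i\in1+I,\ u_1u_2u_3=1\},\\
B(I)&=\{g\in G(I)\mid gv=v\}.
\end{align}
The group $A(I)\cong(1+I)\times(1+I)$ is elementary abelian. To describe $B(I)$, we write $\SL_2(I)$ for the group of matrices in $1+M_2(I)$ of determinant one, and we put
\begin{equation}
w_1=v_1+v_3,\qquad w_2=v_2+v_3,\qquad W=Kw_1\oplus Kw_2.
\end{equation}

\begin{lemma}\label{lem-stab}
Every $g\in1+M_3(I)$ with $gg^T=1$ and $gv=v$ has determinant one. Restriction to $W$ is an isomorphism $B(I)\cong\SL_2(I)$.
\end{lemma}

\begin{proof}
The vectors $v,w_1,w_2$ form a basis defined over $\F_2$, so the condition $g\in1+M_3(I)$ can be tested in this basis. We have
\begin{equation}
\langle v,v\rangle=1,\qquad \langle v,w_i\rangle=0,\qquad \langle w_i,w_i\rangle=0,\qquad \langle w_1,w_2\rangle=1.
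\end{equation}
Thus $W=v^\perp$, and the orthogonal transformations fixing $v$ are the maps $1\oplus h$ with $h$ an isometry of $W$. The form on $W$ is alternating, and $\langle hw_1,hw_2\rangle=\det h$ for any endomorphism $h$ of $W$. Hence $h$ is an isometry if and only if $\det h=1$.
\end{proof}

\begin{lemma}\label{lem-class}
The map
\begin{equation}
\phi:\SL_2(I)\to (I\oplus I,+),\qquad \phi\begin{pmatrix}a&b\\c&d\end{pmatrix}=(ab,cd)
\end{equation}
is a surjective homomorphism. Its kernel is the group of scalar matrices $\diag(u,u)$ with $u\in1+I$. In particular, $B(I)$ is nilpotent of class at most two, and its exponent divides $4$.
\end{lemma}

\begin{proof}
Multiply the displayed matrix on the right by an element of $\SL_2(I)$ with entries $a',b',c',d'$. Using $a^2=d^2=1$, $b^2=c^2=0$ and $a'd'+b'c'=1$, we find
\begin{align}
(aa'+bc')(ab'+bd')&=a^2a'b'+ab(a'd'+b'c')+b^2c'd'=ab+a'b',\\
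(ca'+dc')(cb'+dd')&=c^2a'b'+cd(a'd'+b'c')+d^2c'd'=cd+c'd'.
\end{align}
So $\phi$ is a homomorphism. It is surjective because
\begin{equation}\label{eq-elem}
\phi\begin{pmatrix}1&s\\0&1\end{pmatrix}=(s,0),\qquad \phi\begin{pmatrix}1&0\\t&1\end{pmatrix}=(0,t).
\end{equation}
Since $a$ and $d$ are units, the kernel is given by $b=c=0$, and then $d=a^{-1}=a$. Thus the kernel is central, and both the kernel and the image are elementary abelian.
\end{proof}

\begin{proposition}\label{prop-factor}
We have $G(I)=A(I)\bowtie B(I)$.
\end{proposition}

\begin{proof}
Let $g\in G(I)$ and write $gv=(u_1,u_2,u_3)^T$. Then $u_i\in1+I$, so the matrix $a=\diag(u_1,u_2,u_3)$ is orthogonal. The matrix $b=a^{-1}g$ is orthogonal, lies in $1+M_3(I)$, and fixes $v$. By Lemma \ref{lem-stab} we have $\det b=1$, and hence $\det a=1$. So $g=ab$ with $a\in A(I)$ and $b\in B(I)$. The only diagonal matrix fixing $v$ is the identity, whence $A(I)\cap B(I)=1$.
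\end{proof}

For $s\in I$ and $i\neq j$, the matrix
\begin{equation}
x_{ij}(s)=1+sX_{ij}
\end{equation}
is symmetric, has square $1$ and has determinant $1+s^2=1$. So it belongs to $G(I)$. By \eqref{eq-comm} and \eqref{eq-X}, for distinct $i,j,l$ we have
\begin{equation}\label{eq-x}
\big(x_{ij}(s),x_{jl}(t)\big)=x_{il}(st).
\end{equation}

\begin{proposition}\label{prop-derived}
For every $d\geq0$, we have $G(I)^{(d)}=1$ if and only if $I^{2^d}=0$. Moreover, $G(I)$ is locally finite, and its exponent divides $8$.
\end{proposition}

\begin{proof}
By \eqref{eq-x} and induction on $d$, the group $G(I)^{(d)}$ contains $x_{ij}(s_1\cdots s_{2^d})$ for all $i\neq j$ and all $s_1,\dots,s_{2^d}\in I$. So it is nontrivial if $I^{2^d}\neq0$. The converse is Lemma \ref{lem-comm}(ii).

Finitely many elements of $I$ generate a finite subring of $K$, so $G(I)$ is locally finite.

Let $g\in G(I)$ and $\tau=\tr g\in1+I$. Since $\det g=1$ and $\tr g^{-1}=\tr g^T=\tau$, the Cayley--Hamilton theorem reads $g^3+\tau g^2+\tau g+1=0$. Equivalently,
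\begin{equation}
(g+1)^3=(\tau+1)\,g(g+1).
\end{equation}
Squaring gives $(g+1)^6=0$, and therefore $g^8+1=(g+1)^8=0$.
\end{proof}

We can now state the answer to question (I) in explicit form.

\begin{theorem}\label{thm-finite}
For $n\geq2$, the group $G(I_n)$ has order $2^{5(2^n-1)}$, exponent dividing $8$, and derived length $\lfloor\log_2n\rfloor+1$. It is the product of the elementary abelian subgroup $A(I_n)$ and the subgroup $B(I_n)$ of class at most two, and these intersect trivially.

Consequently, for positive integers $\alpha$ and $\beta$, the finite products of two nilpotent groups of classes $\alpha$ and $\beta$ have bounded derived length if and only if $\alpha=\beta=1$.
\end{theorem}

\begin{proof}
We have $|I_n|=2^{2^n-1}$ and $|A(I_n)|=|I_n|^2$, and Lemmas \ref{lem-stab} and \ref{lem-class} give $|B(I_n)|=|I_n|^3$. Also, $I_n^{2^d}=0$ if and only if $2^d>n$. The first part thus follows from Lemma \ref{lem-class} and Propositions \ref{prop-factor} and \ref{prop-derived}.

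If $\alpha=\beta=1$, the derived length is at most two by \cite{Ito}. Otherwise we may assume that $\beta\geq2$. Let $P$ and $Q$ be finite $2$-groups of classes $\alpha$ and $\beta$. Then $G(I_n)\times P\times Q$ is the product of $A(I_n)\times P$ and $B(I_n)\times Q$, whose classes are $\alpha$ and $\beta$. Its derived length tends to infinity with $n$.
\end{proof}

\subsection{A perfect product of two nilpotent groups}

Theorem \ref{thm-finite} already answers question (II). Indeed, the direct product of the groups $G(I_n)$ is a residually finite insoluble group, and it is the product of an abelian subgroup and a subgroup of class two. In this subsection we show that such a product can even be perfect. We begin with the ring of coefficients.

\begin{lemma}\label{lem-ring}
There is a countable commutative $\F_2$-algebra $K=\F_2\oplus I$, with $I$ a nonzero admissible ideal, such that
\begin{itemize}
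\item[(i)] every element of $I$ is a product of two elements of $I$;
\item[(ii)] if $r\in K$ and $rI=0$, then $r=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=\F_2\oplus J$ be a commutative algebra with $J$ admissible, and let $a\in J$. We first enlarge $L$ so that $a$ becomes a product. Let $M$ be the free $L/aL$-module with basis $y,z$. Since $a^2=0$, the formula
\begin{equation}
\mu(ry+sz,\ r'y+s'z)=a(rs'+sr'),\qquad r,s,r',s'\in L,
\end{equation}
defines a symmetric $L$-bilinear map $\mu:M\times M\to L$, and $\mu(m,m)=0$. We equip $L'=L\oplus M$ with the commutative $L$-bilinear multiplication
\begin{equation}
(r+m)(r'+m')=rr'+\mu(m,m')+rm'+r'm.
\end{equation}
Associativity needs to be checked only on three elements of $M$. There both bracketings give zero, because $\mu$ takes values in $aL$ and $aM=0$. So $L'$ is a commutative algebra containing $L$. Its ideal $J\oplus M$ is admissible of codimension one, and $yz=a$. When $a=0$, we have in addition $ry\neq0$ for every nonzero $r\in L$.

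Now let $L_0=\F_2$ and $J_0=0$. Given a countable algebra $L_i=\F_2\oplus J_i$, we apply this construction successively to all elements of $J_i$, beginning with $0$, and we let $L_{i+1}=\F_2\oplus J_{i+1}$ be the union of the resulting chain. Then $K=\bigcup_iL_i$ and $I=\bigcup_iJ_i$ have the required properties.
\end{proof}

\begin{theorem}\label{thm-perfect}
There is a countably infinite perfect group $G=A\bowtie B$ in which $A$ is elementary abelian and $B$ is nilpotent of class two. The group $G$ is locally finite, has exponent dividing $8$, and has trivial centre.
\end{theorem}

\begin{proof}
Let $I$ be as in Lemma \ref{lem-ring}, and let $G=G(I)$, $A=A(I)$ and $B=B(I)$. A finite admissible ideal is nilpotent, while $I=I^2\neq0$. So $I$ and $G$ are countably infinite. The factorization, the local finiteness and the exponent are given by Propositions \ref{prop-factor} and \ref{prop-derived}.

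Let $H$ be the subgroup generated by all $x_{ij}(s)$ with $s\in I$. By \eqref{eq-x} and Lemma \ref{lem-ring}(i), each generator is a commutator of two generators, so $H$ is perfect. We show that $H$ contains both $A$ and $B$.

For $s,t\in I$ we have $(s+t)^2=0$ and $st(s+t)=0$. Hence
\begin{equation}
x_{ij}(s)\,x_{ij}(t)\,x_{ij}(s+t)=\big(1+(s+t)X_{ij}+stP_{ij}\big)\big(1+(s+t)X_{ij}\big)=1+stP_{ij}.
\end{equation}
By Lemma \ref{lem-ring}(i), it follows that $1+sP_{ij}\in H$ for all $s\in I$. The matrices $1+sP_{13}$ and $1+sP_{23}$ generate $A$, and so $A\subseteq H$.

Next, $H$ contains
\begin{equation}
(1+sP_{i3})\,x_{i3}(s)=1+sY_{i3}=1+s\,w_iw_i^T,\qquad i=1,2.
\end{equation}
These matrices fix $v$. Under the isomorphism $B\cong\SL_2(I)$ they become the elementary matrices in \eqref{eq-elem}, so $\phi$ maps $H\cap B$ onto $I\oplus I$. By \eqref{eq-comm},
\begin{equation}\label{eq-scalar}
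\left(\begin{pmatrix}1&s\\0&1\end{pmatrix},\begin{pmatrix}1&0\\t&1\end{pmatrix}\right)=\begin{pmatrix}1+st&0\\0&1+st\end{pmatrix}.
\end{equation}
Using Lemma \ref{lem-ring}(i) once more, we see that $H\cap B$ contains the kernel of $\phi$. Thus $B\subseteq H$, and $G=H$ is perfect. Equation \eqref{eq-scalar} and Lemma \ref{lem-class} also show that $B$ has class exactly two.

Finally, let $g$ be central in $G$. Then $s[g,X_{ij}]=0$ for all $s\in I$, so $g$ commutes with every $X_{ij}$ by Lemma \ref{lem-ring}(ii). By \eqref{eq-X} it commutes with every $E_{il}$ with $i\neq l$, and hence it is a scalar $u\in1+I$. From $u^2=1$ and $u^3=\det g=1$ we get $u=1$.
\end{proof}

In particular, the solubility theorem of \cite{Keg65} for linear groups over fields does not extend to linear groups over commutative rings.

\subsection{Skew braces with nilpotent multiplicative group}

A \emph{skew brace} is a set $G$ with two group structures $\cdot$ and $\circ$ such that
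\begin{equation}\label{eq-brace}
x\circ(yz)=(x\circ y)\,x^{-1}(x\circ z),
\end{equation}
where $x^{-1}$ is the inverse for $\cdot$. The groups $(G,\cdot)$ and $(G,\circ)$ are called its additive and its multiplicative group.

Smoktunowicz and Vendramin asked whether there is a skew brace with nilpotent multiplicative group and insoluble additive group \cite[Problem 19.90]{Kou}. There is no finite example \cite{TQ} and no two-sided example \cite{Nas}.

\begin{corollary}
There is an infinite skew brace whose multiplicative group is nilpotent of class two and whose additive group is perfect. There are also finite skew braces with multiplicative group of class at most two and additive group of arbitrarily large derived length.
\end{corollary}

\begin{proof}
We use the skew brace of an exact factorization \cite{SV}. If $G=A\bowtie B$, define $(ab)\circ y=ayb$ for $a\in A$, $b\in B$ and $y\in G$. Then $(ab)\circ(a'b')=(aa')(b'b)$, so $(G,\circ)$ is a group isomorphic to $A\times B^{\rm op}$. The identity \eqref{eq-brace} holds because
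\begin{equation}
(ayb)(ab)^{-1}(azb)=ayzb.
\end{equation}
It remains to apply this to the groups of Theorems \ref{thm-perfect} and \ref{thm-finite}.
\end{proof}

\section{Future Research}\label{sec-future}

All of our examples are $2$-groups, and we do not decide question (I) for groups of odd order. By Theorem \ref{thm-transfer}, any insoluble Lie algebra $\fa\bowtie\fb$ over $\F_p$ with nilpotent factors would give a negative answer for $p$-groups. For odd $p$ such a Lie algebra must be infinite dimensional \cite{Pan}. Read in the other direction, the theorem shows that a bound for finite $p$-groups would imply the same bound for matched pairs of Lie algebras over $\F_p$ of arbitrary dimension. The Lie algebra problem is therefore a natural first step.

Our infinite examples are locally finite $2$-groups, and so their finitely generated subgroups are nilpotent. It would be interesting to know whether every product of two nilpotent groups is at least locally soluble.

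\end{document}
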